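\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\avg}{avg}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\title{Newvectors of large depth on $\GL_3$ and mass equidistribution with a power saving}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mass of a cuspidal newform on $\GL_3$ equidistributes on $\SL_3(\Z)\backslash\SL_3(\R)/\SO(3)$ with a power saving, when every constituent of its local Langlands parameter at some prime is highly ramified. This covers newforms of level $p^c$, $c\to\infty$, which are supercuspidal at $p$, and twists of a fixed form by characters of conductor $p^c$. The result is unconditional, holds for each individual form, and depends only logarithmically on the Laplace eigenvalue and on the rest of the level. The proof replaces the newvector by a vector whose spectrum along the Heisenberg group lies on a hyperbola. We also obtain equidistribution of the mass on cubic tori.
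\end{abstract}
\maketitle

\section{Introduction}

In \cite{KMV} Kowalski, Michel and VanderKam considered the integrals
\begin{equation}\label{eq:gl2}
\int_{\Gamma_0(q)\backslash\mathbb H}\varphi(z)\,y^k|f(z)|^2\,\frac{dx\,dy}{y^2},
\end{equation}
where $f$ is an $L^2$-normalized holomorphic newform of weight $k$ and level $q$, and $\varphi$ is a fixed function of level one. They conjectured that \eqref{eq:gl2} tends to the mean value of $\varphi$ as $q\to\infty$. This is quantum unique ergodicity in the level aspect.

Nelson \cite{Ne1} proved the conjecture for squarefree $q$. Nelson, Pitale and Saha \cite{NPS} proved it in general, and obtained a power saving when $q$ is a high power of a prime. Later work treats test functions of higher level \cite{Hu2}, restrictions to nonsplit tori \cite{Hu1}, compact quotients \cite{Ne2}, and locally uniform convergence of the density \cite{GP}. All of this is for $\GL_2$, where the power savings come from the triple product formula.

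No such formula is available for $\GL_3$, and the results in higher rank are of a different kind. Silberman and Venkatesh \cite{SV} use measure rigidity to treat compact quotients in the eigenvalue aspect, without a rate. Brumley, Marshall, Matz and Peterson \cite{BMMP} allow the lattice to vary, but average over the spectrum. Special families have also been treated: degenerate Eisenstein series \cite{Zh} and, under the generalized Riemann hypothesis, Saito--Kurokawa lifts \cite{JLS}. We know of no result in the literature for individual cusp forms on $\GL_3$ in the level aspect.

Here we prove the analogue for $\GL_3$ of the power saving of \cite{NPS}, for representations whose local parameter has only highly ramified constituents. Let $\pi$ be a unitary cuspidal representation of $\GL_3(\A_\Q)$ of conductor $q$, and let $f\in\pi$ be a newform of norm one on $X=Z(\A)\GL_3(\Q)\backslash\GL_3(\A)$. Let $s_p$ be the least slope of a constituent of the parameter of $\pi_p$ (Definition \ref{def:slope}), and put
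\begin{equation}\label{eq:D}
D(\pi)=\prod_p\max\{1,p^{\delta s_p-1}\},\qquad \delta=10^{-7}.
\end{equation}
Our main result, Theorem \ref{thm:main}, states that for test functions $\varphi$ of level $l$,
\begin{equation}\label{eq:main}
\int_X\varphi|f|^2=\int_X\varphi+O\left(l\,\|\varphi\|_{C^5}\,\frac{\log(2q\Lambda)}{D(\pi)}\right),
\end{equation}
with an absolute implied constant. For a Maass form, $\Lambda$ is comparable to one plus the Laplace eigenvalue. If $q=p^c$ with $p$ fixed and $\pi_p$ is supercuspidal, then $D(\pi)\gg_p q^{\delta/3}$.

The central character and the primes are arbitrary, and we have not optimized $\delta$. The estimate gives nothing if every $\pi_p$ has a constituent of small slope. This happens for squarefree $q$, and also for $q=p^c$ if $\pi_p$ is induced from $\GL_2\times\GL_1$ with an unramified character on $\GL_1$.

\subsection{Local structure of the newvector}
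We cut the newvector into pieces in the Kirillov model and prove three facts.
\begin{enumerate}
\item[(i)] A compact group of lower unipotent matrices acts on the newvector by multiplication by explicit phases (Proposition \ref{prop:lower}).
\item[(ii)] The pieces have disjoint spectra under this group (Corollary \ref{cor:disjoint}). Their cross terms therefore vanish against any test function of small level.
\item[(iii)] Up to translation, each piece is a sum of eigenvectors for a large compact subgroup of the Heisenberg group. The characters that occur are trivial on its center, and are the points $(t^{-1},t)$ of a hyperbola (Proposition \ref{prop:hyperbola}).
\end{enumerate}
For $\GL_2$, Hu \cite[\S2.3, \S4]{Hu1} computes the action of lower unipotent matrices in the Kirillov model from ratios of twisted epsilon factors, which he evaluates by stationary phase. We use this technique for (i). Our twists are by representations of $\GL_2$, and the ratio is given by a theorem of Deligne and Henniart \cite{DH}. The eigenvectors in (iii) are variants of Howe vectors \cite{Ba}.

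\subsection{Application to mass equidistribution}
By (ii) and (iii) we may replace $f$ by a sum $F=\sum_tF_t$ of eigenvectors. Then
\[
\int_X\varphi|F|^2=\sum_{t,t'}\int_X\widehat\varphi(g;\,t^{-1}-t'^{-1},\,t-t')\,F_t(g)\overline{F_{t'}(g)}\,dg,
\]
where $\widehat\varphi(g;\cdot,\cdot)$ denotes the Fourier coefficients of $\varphi$ along a $p$-adic horosphere through $g$. Only characters trivial on the center occur. After the main term is removed, the sum of the squares of these coefficients is small (Proposition \ref{prop:horo}).

A chord of a conic almost determines its endpoints, as in Zygmund's $L^4$ estimate \cite{Zy}. So each coefficient occurs for few pairs $(t,t')$, unless $t'$ is close to $\pm t$, and Cauchy--Schwarz applies. The remaining pairs are grouped together and estimated on a smaller horosphere. Since $X$ is not compact, we must also bound the mass in the cusp. We do this by adapting Soundararajan's use of the Hecke relations \cite{So} (Proposition \ref{prop:cusp}). Neither bounds for $L$-values nor measure classification are needed.

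\subsection{Organization of the paper}
Section 2 fixes notation and states the results that we quote. Section 3 proves (i)--(iii). Section 4 bounds the mass in the cusp, and Section 5 bounds the Fourier coefficients of the test function. Section 6 proves \eqref{eq:main} and applies it to cubic tori.

\section{Notations and previous results}

Let $G=\GL_3$, with center $Z$, and let $H=\GL_2$, embedded in $G$ by $h\mapsto\diag(h,1)$. Let $N\subset G$ and $N_H\subset H$ be the upper unipotent subgroups. We write
\[
n(x,y,z)=\begin{pmatrix}1&x&z\\&1&y\\&&1\end{pmatrix},\qquad
u(\mathbf x)=\begin{pmatrix}1_2&\mathbf x\\&1\end{pmatrix},\qquad
v(\mathbf y)=\begin{pmatrix}1_2&\\\mathbf y&1\end{pmatrix},
\]
where $\mathbf x$ is a column and $\mathbf y$ is a row. Let $e_1$ be the column ${}^t(1,0)$.

Let $\A$ be the adele ring of $\Q$, and let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(x)=e^{2\pi ix}$. Let $K=G(\Zh)$. Let $K(l)\subset K$ be the principal congruence subgroup, and let $K_1(q)\subset K$ consist of the matrices with last row $(0,0,1)$ modulo $q$. Groups act on functions by right translation. The symbol $\avg$ denotes the integral against a Haar probability measure. We write $\tau(d)$, $\omega(d)$ and $\rad(d)$ for the number of divisors of $d$, the number of its prime divisors, and the product of these primes.

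Give $X=Z(\A)G(\Q)\backslash G(\A)$ its invariant probability measure. Fix a basis $X_1,\dots,X_8$ of $\mathfrak{sl}_3(\R)$. Let $\|\varphi\|_{C^5}$ be the maximum of $\|\mathcal D\varphi\|_\infty$ over monomials $\mathcal D$ of degree at most $5$ in the $X_i$. For a smooth unit vector $F$ in a unitary cuspidal representation, put
\[
\Lambda(F)=1+\sum_i\|X_iF\|^2.
\]
A \emph{newform} in a representation of conductor $q$ is a smooth vector fixed by $K_1(q)$. Its archimedean component is arbitrary.

\subsection{Heights and matrix coefficients}
An element $g\in G(\A)$ defines the lattice of row vectors
\[
L_g=\{xg_\infty:\ x\in\Q^3,\ xg_{\rm fin}\in\Zh^3\}\subset\R^3.
\]
Let $\mu_1\le\mu_2\le\mu_3$ be its successive minima, and put $\Ht(g)=\mu_3/\mu_1$. This is a right $K$-invariant function on $X$.

\begin{lem}\label{lem:sobolev}
Fix a compact neighborhood $B$ of $1$ in $\SL_3(\R)$. For $\Psi\in L^2(X)$,
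\begin{equation}\label{eq:cover}
\int_B\avg_{k\in K(l)}|\Psi(gbk)|^2\,db\ll l^9\Ht(g)^2\|\Psi\|_2^2.
\end{equation}
If $\Psi$ is smooth and $K(l)$-invariant, then $|\Psi(g)|\ll l^5\Ht(g)\max_{\deg\mathcal D\le5}\|\mathcal D\Psi\|_2$.
\end{lem}

\begin{proof}
Two points of $B\times K/Z(\Zh)$ with the same image $gbk$ in $X$ differ by an automorphism of $L_g$ of bounded norm. Writing it in a reduced basis, we see that there are $O(\prod_{i<j}\mu_j/\mu_i)=O(\Ht(g)^2)$ possibilities. As $[K:K(l)]\le l^9$, this gives \eqref{eq:cover}. The second claim follows from the Sobolev inequality in dimension $8$.
\end{proof}

The determinant maps $X$ onto the compact group $C=\A^\times/\Q^\times(\A^\times)^3\simeq\Zh^\times/(\Zh^\times)^3$. Let $\Pi$ be the conditional expectation onto functions on $C$. It commutes with right translations. The quotient $C/\det K(l)$ has order at most $3^{\omega(l)}$, so
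\begin{equation}\label{eq:Pi}
0\le\Pi\Psi\le3^{\omega(l)}\int_X\Psi\qquad\text{if $\Psi\ge0$ is $K(l)$-invariant.}
\end{equation}

For an integer $d\ge1$ let $a_d=\diag(d^{-1},1,d)\in G(\A_{\rm fin})$, and put
\[
N_d=a_dN(\Zh)a_d^{-1}=\{n(x,y,z):\ x,y\in d^{-1}\Zh,\ z\in d^{-2}\Zh\}.
\]

\begin{lem}\label{lem:mixing}
If $\Psi_1,\Psi_2\in L^2(X)$ are $K(l)$-invariant and killed by $\Pi$, then
\[
|\langle a_d^{\pm1}\Psi_1,\Psi_2\rangle|\le l^8\,\frac{\tau(d^2)}{d}\,\|\Psi_1\|_2\|\Psi_2\|_2.
\]
\end{lem}

\begin{proof}
By strong approximation, $\ker\Pi$ has no nonzero $\SL_3(\Q_p)$-invariant vector, for any $p$. In such a representation, Oh's theorem \cite[Theorem 1.1]{Oh}, applied to the highest root, bounds the matrix coefficient of two unit vectors at $\diag(p^{-r},1,p^r)$ by $(2r+1)p^{-r}\sqrt{d_1d_2}$. Here $d_1,d_2$ are the dimensions of their $\SL_3(\Z_p)$-spans, which are at most $p^{8v_p(l)}$. Decompose $\ker\Pi$ into irreducible representations of $\prod_{p\mid d}\SL_3(\Q_p)$ and multiply the local bounds, as in \cite{COU}.
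\end{proof}

\subsection{Kirillov model}
In the rest of this section $\pi$ is an irreducible unitary generic representation of $G(\Q_p)$ of conductor $p^c$, realized in its Whittaker model for $n(x,y,z)\mapsto\psi(x+y)$. We omit $\Q_p$ from the names of groups.

The restriction map $W\mapsto W|_H$ is injective \cite{Be}. Its image contains every smooth $(N_H,\psi)$-equivariant function with compact support modulo $N_H$ \cite{GK}. Let $W_0$ be the newvector \cite{JPSS1}, normalized by $W_0(1)=1$. By \cite{Ma,Mi},
\begin{equation}\label{eq:newvector}
L(s,\pi)=1\quad\Longrightarrow\quad W_0|_H\text{ is supported on }N_HH(\Z_p).
\end{equation}

Let $\sigma$ be an irreducible generic representation of $H$, and let $W'$ be in its $\psi^{-1}$-Whittaker model. Put $w=\left(\begin{smallmatrix}0&1\\1_2&0\end{smallmatrix}\right)\in G$. After the substitution $h\mapsto\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right){}^th^{-1}$ in the dual integral, the local functional equation of \cite{JPSS2} reads
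\begin{equation}\label{eq:FE}
\int_{N_H\backslash H}W(wh)W'(h)|\det h|^{s-\frac12}dh
=\gamma(s,\pi\times\sigma,\psi)\int_{N_H\backslash H}W(h)W'(h)|\det h|^{s-\frac12}dh.
\end{equation}
The left integral converges for $\Re s\ll0$ and the right one for $\Re s\gg0$. If the $L$-factors of $\pi\times\sigma$ and its contragredient are trivial, both are Laurent polynomials in $p^{-s}$.

We also need completeness of Whittaker functions \cite[Lemme 3.2]{JPSS1}: a smooth $(N_H,\psi)$-equivariant function on $H$, compactly supported modulo $N_H$, is zero if its integral against $W'$ vanishes for all such $\sigma$ and $W'$.

\subsection{Slopes and epsilon factors}

\begin{defn}\label{def:slope}
The slope of an irreducible representation of the Weil group of $\Q_p$ is its Swan conductor divided by its dimension. The slopes of a representation of $\GL_n(\Q_p)$ are those of the irreducible constituents of the Weil group representation underlying its Langlands parameter. We write $s(\pi)$ for the least slope of $\pi$.
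\end{defn}

If $s(\pi)>0$, then $L(s,\pi)=1$ and $c\ge3s(\pi)+3$. If $\pi$ is supercuspidal, then $s(\pi)=c/3-1$. If $\pi$ is the twist of an unramified representation by a character of conductor $p^r$, $r\ge1$, then $s(\pi)=r-1$.

\begin{theo}[Deligne--Henniart, {\cite[Th\'eor\`eme 4.6]{DH}}]\label{thm:DH}
Let $\rho$ be a representation of the Weil group with least slope $\beta>0$. There is $\alpha\in\Q_p^\times$ such that $\epsilon(\rho\otimes V,\psi)=\det V(\alpha)$ for every virtual representation $V$ of dimension zero whose constituents have slope less than $\beta/2$.
\end{theo}

For $m\ge1$ let $H_m=1+p^mM_2(\Z_p)$.

\begin{cor}\label{cor:gamma}
Suppose that $2m\le s(\pi)$. There are $\kappa\ne0$ and $\alpha\in p^c\Z_p^\times$ such that, for every irreducible generic $\sigma$ with a nonzero $H_m$-fixed vector,
\[
\gamma(s,\pi\times\sigma,\psi)=\kappa\,\omega_\sigma(\alpha)|\alpha|^{2s-1},
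\]
where $\omega_\sigma$ is the central character. The $L$-factors of $\pi\times\sigma$ and its contragredient are trivial.
\end{cor}

\begin{proof}
The local Langlands correspondence preserves factors of pairs \cite{HT} and depth \cite{ABPS}. So the slopes of $\sigma$ are at most $m-1<s(\pi)/2$. The tensor product of the two parameters then has no inertia invariants, and the $L$-factors are trivial. Apply Theorem \ref{thm:DH}, with $V$ the parameter of $\sigma\otimes|\det|^{s-1/2}$ minus twice the trivial representation. This gives the formula with $\kappa=\epsilon(\frac12,\pi,\psi)^2$. Taking $\sigma$ unramified shows that $|\alpha|=p^{-c}$.
\end{proof}

\section{Decomposition of the newvector and vanishing of cross terms}

We keep the local notation. Fix an integer $J\ge1$ with $4J\le s(\pi)$, and apply Corollary \ref{cor:gamma} with $m=2J$. Put
\[
V_J=\{v(\alpha\mathbf y):\ \mathbf y\in p^{-2J}\Z_p^2\}.
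\]
Since $c\ge12J$, the elements of this compact abelian group are congruent to $1$ modulo $p^{10J}$.

\begin{prop}\label{prop:lower}
For $\mathbf y\in p^{-2J}\Z_p^2$ and $h\in H$,
\[
W_0(h\,v(\alpha\mathbf y))=\psi(\mathbf yh^{-1}e_1)\,W_0(h).
\]
\end{prop}

\begin{proof}
We first show that every $H_{2J}$-invariant $W\in\pi$ satisfies
\begin{equation}\label{eq:w}
W(wh)=\kappa\,W(\alpha^{-1}h)\qquad(h\in H),
\end{equation}
where $\alpha^{-1}$ is a scalar in $H$. Call the difference of the two sides $\Phi(h)$. On each set $|\det h|=p^j$ it has compact support modulo $N_H$, by the usual support condition for Whittaker functions. By completeness, it suffices to show that its integral over this set against each $W'$ vanishes.

If $\sigma$ has no nonzero $H_{2J}$-fixed vector, this holds because $\Phi$ is $H_{2J}$-invariant. Otherwise Corollary \ref{cor:gamma} turns the right side of \eqref{eq:FE} into
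\[
\kappa\int_{N_H\backslash H}W(\alpha^{-1}h)W'(h)|\det h|^{s-\frac12}dh.
\]
Both sides of \eqref{eq:FE} are Laurent polynomials, and we compare their coefficients. This proves \eqref{eq:w}.

Now let $W_1=v(\alpha\mathbf y)W_0$. For $k\in H_{2J}$ we have
\[
k\,v(\alpha\mathbf y)=v(\alpha\mathbf y)\,v(\alpha\mathbf y(k^{-1}-1))\,k.
\]
The last two factors fix $W_0$, because $\alpha\mathbf y(k^{-1}-1)\in p^c\Z_p^2$. So \eqref{eq:w} applies to both $W_0$ and $W_1$. Write $\mathbf yh^{-1}=(y_1,y_2)$. A matrix computation gives
\[
w\,(\alpha h)\,v(\alpha\mathbf y)=w\,v(\mathbf yh^{-1})\,(\alpha h)=n(y_1,0,y_2)\,w\,(\alpha h).
\]
Hence $\kappa W_1(h)=W_1(w\,\alpha h)=\psi(y_1)W_0(w\,\alpha h)=\kappa\psi(y_1)W_0(h)$.
\end{proof}

Consider the subgroup
\[
H_*=\left\{\begin{pmatrix}k_{11}&k_{12}\\k_{21}&k_{22}\end{pmatrix}\in H(\Z_p):\ k_{11}\in1+p^J\Z_p,\ k_{21}\in p^{2J}\Z_p\right\}.
\]
Let $W_*\in\pi$ be the vector whose restriction to $H$ equals $W_0$ on $N_HH_*$ and vanishes elsewhere.

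\begin{cor}\label{cor:disjoint}
We have $W_0=\sum_{k\in H(\Z_p)/H_*}kW_*$. Each $kW_*$ is a linear combination of $V_J$-translates of $W_0$. No character of $V_J$ occurs in two different summands.
\end{cor}

\begin{proof}
For $b\in(\Z/p^{2J})^2$, let $W^b$ be the component of $W_0$ on which $V_J$ acts by $v(\alpha\mathbf y)\mapsto\psi(\mathbf yb)$. By Proposition \ref{prop:lower} and \eqref{eq:newvector},
\[
W^b(h)=W_0(h)\cdot\mathbf 1[h^{-1}e_1\equiv b\bmod p^{2J}].
\]
Put $\Sigma=H_*e_1=(1+p^J\Z_p)\times p^{2J}\Z_p$. The group $H_*$ contains the stabilizer of $e_1$ in $H(\Z_p)$. So the sets $k\Sigma$, $k\in H(\Z_p)/H_*$, partition the primitive vectors of $\Z_p^2$, and
\[
(kW_*)(h)=W_0(h)\cdot\mathbf 1[h^{-1}e_1\in k\Sigma].
\]
Each $k\Sigma$ is a union of classes $b$ modulo $p^{2J}$, and $kW_*$ is the sum of the corresponding $W^b$.
\end{proof}

\begin{prop}\label{prop:hyperbola}
We have $W_*=\sum_{t\in(\Z/p^J)^\times}W_t$, where
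\[
n(x,y,z)W_t=\psi(t^{-1}x+ty)\,W_t\qquad\text{for }x,y\in p^{-J}\Z_p,\ z\in p^{-2J}\Z_p.
\]
\end{prop}

\begin{proof}
Lift $t$ to $\Z_p^\times$, and let $H_{*,t}$ be the set of $k\in H_*$ with $k_{22}\equiv t\bmod p^J$. Let $W_t|_H$ equal $W_0$ on $N_HH_{*,t}$ and vanish elsewhere. It is enough to check the transformation law after restriction to $H$.

We have $W_t(h\,n(0,y,z))=\psi(h_{21}z+h_{22}y)W_t(h)$, and the phase is $\psi(ty)$ on the support of $W_t|_H$. Next, for $k\in H_{*,t}$,
\[
\begin{pmatrix}1&-x/t\\0&1\end{pmatrix}k\begin{pmatrix}1&x\\0&1\end{pmatrix}
=\begin{pmatrix}k_{11}-k_{21}x/t&\ k_{12}+(k_{11}-k_{22}/t)x-k_{21}x^2/t\\k_{21}&k_{22}+k_{21}x\end{pmatrix}
\]
lies in $H_{*,t}$. Thus right multiplication by $n(\pm x,0,0)$ preserves $N_HH_{*,t}$, and $n(x,0,0)$ multiplies $W_t$ by $\psi(x/t)$.
\end{proof}

\section{Decay of mass in the cusp}

We return to global notation. We need a bound which applies to translates of newforms as well as to newforms.

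\begin{prop}\label{prop:cusp}
Let $F$ be a smooth $K(M)$-invariant unit vector in an irreducible unitary cuspidal representation of $G(\A)$. For $Y\ge1$,
\[
\int_{\{g\in X:\ \Ht(g)>Y\}}|F|^2\ll Y^{-1/22}\log(2M\Lambda(F)).
\]
\end{prop}

\begin{proof}
Write $\Lambda=\Lambda(F)$ and $\mathcal L=\log(2M\Lambda)$. If $\Ht(g)>Y$, then $\mu_2/\mu_1$ or $\mu_3/\mu_2$ exceeds $Y^{1/2}$. The involution $g\mapsto{}^tg^{-1}$ replaces $L_g$ by its dual, so it exchanges these ratios up to bounded factors. It preserves the hypotheses on $F$, and changes $\Lambda$ by a bounded factor. It is therefore enough to show that, for $T\ge8$, the set $\mu_2/\mu_1>2T$ has mass $O(T^{-1/11}\mathcal L)$.

\emph{Unfolding.} Let $P=ZUH$ be the stabilizer of the line $\Q(0,0,1)$, where $U=\{u(\mathbf x)\}$. Write $g=zuhk$, with $k\in\mathbf K=\mathrm O(3)K$. Using the Euclidean norm at infinity and the maximum norm at finite places, put
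\[
\vartheta(g)=\vartheta(h)=\min_{0\ne\eta\in\Q^2}\prod_v\|\eta h_v\|_v,\qquad \nu_v(h)=\|(0,1)h_v\|_v.
\]
Thus $\vartheta(g)$ is the minimum of the projection of $L_g$ orthogonal to $(0,0,1)g_\infty$, divided by the length of a primitive vector of $L_g$ in that direction. If $\vartheta(g)>1$, this primitive vector is the unique shortest vector of $L_g$ up to sign. Hence the subset $\vartheta>1$ of $Z(\A)P(\Q)\backslash G(\A)$ injects into $X$. Conversely, a point with $\mu_2/\mu_1>2T$ has a representative with $\vartheta\ge\mu_2/\mu_1-1/2>T$. So we must bound
\[
m(T)=\int_{Z(\A)P(\Q)\backslash G(\A)}\mathbf 1[\vartheta>T]\,|F|^2,
\]
and we know that $m(T)\le\|F\|^2=1$ for $T\ge1$.

Put $F^\psi(g)=\int_{(\Q\backslash\A)^2}F(u(\mathbf x)g)\psi(-x_2)\,d\mathbf x$, and let $P_H\subset H$ be the stabilizer of the row $(0,1)$. The constant term of $F$ along $U$ vanishes, and $H(\Q)$ permutes the other Fourier coefficients transitively. Parseval's identity gives
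\begin{equation}\label{eq:unfold}
m(T)=\int_{\vartheta(h)>T}|F^\psi(hk)|^2\,d\lambda,\qquad d\lambda=|\det h|^{-1}dh\,dk\ \text{ on }\ (P_H(\Q)\backslash H(\A))\times\mathbf K,
\end{equation}
for suitably normalized Haar measures. Moreover
\begin{equation}\label{eq:freq}
F^\psi(hu(\mathbf x)k)=\psi((0,1)h\mathbf x)F^\psi(hk).
\end{equation}
Taking $\mathbf x\in M\Zh^2$ shows that $F^\psi(hk)=0$ unless $\nu_p(h)\le|M|_p^{-1}$ for every prime $p$. Differentiating \eqref{eq:freq} in $\mathbf x\in\R^2$ gives $\nu_\infty^2|F^\psi|^2\ll\sum_i|(X_iF)^\psi|^2$. By \eqref{eq:unfold} for the forms $X_iF$, we get
\begin{equation}\label{eq:energy}
\int_{\vartheta>1}\nu_\infty^2|F^\psi|^2\,d\lambda\ll\Lambda.
\end{equation}

Let $r(h)$ be the number of primes $\ell\nmid M$ with $\nu_\ell(h)<1$. If $\vartheta(h)>1$ and $F^\psi(hk)\ne0$, then $1<\prod_v\nu_v\le2^{-r}M\nu_\infty$. Thus $r\ll\mathcal L+\nu_\infty^2/\Lambda$, and \eqref{eq:energy} yields
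\begin{equation}\label{eq:overlap}
\int_{\vartheta>1}r\,|F^\psi|^2\,d\lambda\ll\mathcal L.
\end{equation}

\emph{Hecke relations.} Let $\ell\nmid M$ be prime, and let $\zeta$ be the scalar matrix $\ell$ in $H(\Q_\ell)\subset H(\A)$. The Satake parameters $\beta_1,\beta_2,\beta_3$ at $\ell$ satisfy $|\beta_1\beta_2\beta_3|=1$ and $|\beta_i|^{\pm1}\le\ell^{5/14}$, by Kim and Sarnak \cite{KS}. By Shintani's formula \cite{Sh}, the spherical Whittaker function at $\diag(\ell^{a+b},\ell^b,1)$ is $\ell^{-a-b}$ times the Schur polynomial $s_{(a+b,b,0)}(\beta)$ if $a,b\ge0$, and is zero otherwise. By Weyl's character formula, this Schur polynomial satisfies in $b\ge0$ the linear recurrence with characteristic roots $\beta_1\beta_2,\beta_1\beta_3,\beta_2\beta_3$. The coefficients of the recurrence are $O(\ell^{5/14})$, and its constant coefficient has modulus one.

By cuspidality, $F^\psi(g)=\sum_{\gamma\in\Q^\times}W_F(\diag(\gamma,1,1)g)$, where $W_F$ is the global Whittaker function. Left multiplication by $\diag(\gamma,1,1)$ does not change $\nu_\ell=\ell^{-b}$, and $\zeta$ increases $b$ by one. So if $\nu_\ell(h)\le1$, the sequence $\ell^jF^\psi(\zeta^jhk)$, $j\ge0$, satisfies the same recurrence. In particular,
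\[
|F^\psi(hk)|^2\ll\ell^{5/7}\sum_{j=1}^3\ell^{2j}|F^\psi(\zeta^jhk)|^2.
\]
Integrate this over the set $\vartheta>T$, $\nu_\ell\le1$, and substitute $h'=\zeta^jh$. The factor $\ell^{2j}$ cancels against the change in $|\det h|^{-1}$. We have $\vartheta(h')=\ell^{-j}\vartheta(h)$ and $\nu_\ell(h')<1$. Hence for $\ell\le T^{1/3}$,
\[
m(T)\ll T^{5/21}\int_{\vartheta>1,\ \nu_\ell<1}|F^\psi|^2\,d\lambda.
\]
Sum over all primes $\ell\le T^{1/3}$, using $m(T)\le1$ for those dividing $M$. By \eqref{eq:overlap},
\[
\frac{T^{1/3}}{\log T}\,m(T)\ll T^{5/21}\mathcal L+\omega(M).
\]
Since $1/3-5/21>1/11$, we obtain $m(T)\ll T^{-1/11}\mathcal L$.
\end{proof}

\section{Fourier coefficients of test functions along horospheres}

For a bounded function $\varphi$ on $X$ and $a,b\in\Z/d$, put
\[
\widehat\varphi_d(g;a,b)=\avg_{n(x,y,z)\in N_d}\varphi(g\,n(x,y,z))\,\psi(ax+by),\qquad
B_d(g)=\Big(\sum_{a,b\bmod d}|\widehat\varphi_d(g;a,b)|^2\Big)^{1/2}.
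\]
The function $B_d$ is right $N_d$-invariant, and $B_d\le\|\varphi\|_\infty$ by Bessel's inequality. We improve this by Margulis's thickening argument, applied to the square of a short average of $\varphi$ as in Venkatesh \cite[\S3]{Ve}.

\begin{prop}\label{prop:horo}
Let $\varphi$ be smooth and $K(l)$-invariant, with $\Pi\varphi=0$ and $\|\varphi\|_{C^5}\le1$. If $\rad(d)\mid l$, then
\[
B_d(g)\ll l^7\,\Ht(ga_d)^{1/2}\,d^{-1/90}.
\]
\end{prop}

\begin{proof}
Let $e=\prod_pp^{\lfloor v_p(d)/30\rfloor}$, so that $d^{1/30}/l\le e\le d^{1/30}$. Put
\[
\varphi_e(g)=\avg_{z\in e^{-1}\Zh}\varphi(g\,n(0,0,z)),\qquad \Theta=|\varphi_e|^2,\qquad l'=le^2.
\]
Both functions are $K(l')$-invariant, and $\|\Theta\|_{C^5}\ll1$. The characters defining $B_d$ are trivial on the center of $N_d$, so $\varphi$ and $\varphi_e$ have the same coefficients. By Bessel's inequality,
\begin{equation}\label{eq:bessel}
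B_d(g)^2\le\avg_{n\in N_d}\Theta(gn).
\end{equation}

We first bound $\Pi\Theta$. If $z$ has order $e'$ modulo $\Zh$, then $n(0,0,z)\in Ka_{e'}K$. Such $z$ make up a proportion at most $e'/e$ of $e^{-1}\Zh$. Lemma \ref{lem:mixing} gives
\[
\int_X\Theta=\avg_{z\in e^{-1}\Zh}\langle n(0,0,z)\varphi,\varphi\rangle\le\frac{l^8}{e}\sum_{e'\mid e}\tau(e'^2)\ll l^8e^{-2/3}.
\]
As $3^{\omega(l')}=3^{\omega(l)}\ll l$, it follows from \eqref{eq:Pi} that
\begin{equation}\label{eq:PiTheta}
\Pi\Theta\ll l^{10}d^{-1/45}.
\end{equation}

Now let $\Theta_0=\Theta-\Pi\Theta$ and $\Psi(x)=\avg_{k\in K(l')}\Theta_0(xka_d^{-1})$. The function $x\mapsto\Theta_0(xa_d^{-1})$ is invariant under $G(\Z_p)$ for $p\nmid l$, and under the lower triangular elements of $K(l')$. By the Iwahori factorization at the primes dividing $l$, the average defining $\Psi$ may be taken over $N(\Zh)\cap K(l')$ instead. Therefore
\[
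\avg_{n\in N_d}\Theta_0(gn)=\avg_{n\in N(\Zh)}\Psi(ga_dn).
\]
Derivatives at infinity commute with translations at finite places and preserve $\ker\Pi$. So Lemma \ref{lem:mixing} gives $\|\mathcal D\Psi\|_2\ll l'^8\tau(d^2)/d$ for $\deg\mathcal D\le5$. By Lemma \ref{lem:sobolev},
\[
\Big|\avg_{n\in N_d}\Theta_0(gn)\Big|\ll\Ht(ga_d)\,l^{13}e^{26}\,\frac{\tau(d^2)}{d}\ll\Ht(ga_d)\,l^{13}d^{-1/10}.
\]
Together with \eqref{eq:bessel} and \eqref{eq:PiTheta}, this proves the proposition.
\end{proof}

\section{Application to mass equidistribution}

In this section $\pi$ is an irreducible unitary cuspidal representation of $G(\A)$ of conductor $q$. We put $s_p=s(\pi_p)$, and define $\delta$ and $D(\pi)$ by \eqref{eq:D}.

\subsection{Equidistribution on the whole space}

\begin{theo}\label{thm:main}
Let $f\in\pi$ be a newform of norm one, and put $\Lambda=\Lambda(f)$. For every $l\ge1$ and every smooth $K(l)$-invariant function $\varphi$ on $X$ with $\|\varphi\|_{C^5}<\infty$,
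\[
\left|\int_X\varphi|f|^2-\int_X\varphi\right|\ll l\,\|\varphi\|_{C^5}\,\frac{\log(2q\Lambda)}{D(\pi)}.
\]
The implied constant is absolute.
\end{theo}

Functions on $\SL_3(\Z)\backslash\SL_3(\R)/\SO(3)$ are covered by $l=1$. The slopes listed after Definition \ref{def:slope} give the following special cases.

\begin{cor}\label{cor:cases}
Fix $\varphi$ as in Theorem \ref{thm:main}.
\begin{enumerate}
\item If $\pi_p$ is supercuspidal for every $p\mid q$, then
\[
\int_X\varphi|f|^2=\int_X\varphi+O_\varphi\big(\rad(q)^2\,q^{-\delta/3}\log(2q\Lambda)\big).
\]
\item If $\pi=\pi'\otimes\chi$, where $\chi$ is a Dirichlet character of conductor $m$ prime to the conductor of $\pi'$, then the same holds with error $O_\varphi(\rad(m)^2\,m^{-\delta}\log(2q\Lambda))$.
\end{enumerate}
\end{cor}

The theorem will follow from an estimate for vectors with spectrum on the hyperbola.

\begin{prop}\label{prop:bilinear}
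Let $R\mid q$. Let $F\in\pi$ be a smooth $K(q)$-invariant unit vector of the form $F=\sum_{t\in(\Z/R)^\times}F_t$, where
\[
n(x,y,z)F_t=\psi(t^{-1}x+ty)F_t\qquad\text{for }n(x,y,z)\in N_R.
\]
Let $\varphi$ be as in Proposition \ref{prop:horo}, and suppose that $\rad(R)\mid l$. Then
\[
\int_X\varphi|F|^2\ll l^7R^{-1/180000}\log(2q\Lambda(F)).
\]
\end{prop}

\begin{proof}
Put $\mathcal L=\log(2q\Lambda(F))$, $\Delta=R^{1/90}$ and $Y=R^{1/8100}$. For $d\mid R$ the vector $a_d^{-1}F$ is fixed by $K(q^3)$, so Proposition \ref{prop:cusp} gives
\begin{equation}\label{eq:bad}
\int_{\Ht(ga_d)>Y}|F(g)|^2\,dg\ll Y^{-1/22}\mathcal L.
\end{equation}
At this cost we restrict the integral to $X'=\{g:\Ht(ga_R)\le Y\}$, which is right $N_R$-invariant. We have
\[
\int_{X'}\varphi|F|^2=\sum_{t,t'}I(t,t'),\qquad I(t,t')=\int_{X'}\varphi\,F_t\overline{F_{t'}}.
\]
We split the sum according to the size of $\varrho(t,t')=\gcd(t^2-t'^2,R)$.

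\emph{Pairs with $\varrho\le\Delta$.} We claim that on these pairs the map
\[
(t,t')\mapsto(t^{-1}-t'^{-1},\,t-t')\in(\Z/R)^2
\]
has fibers of size at most $2^{\omega(R)}\Delta$. A pair with the same image as $(t,t')$ has the form $(t+j,t'+j)$, where
\[
(t-t')\,j\,(j+t+t')\equiv0\pmod R.
\]
Let $p^J\,\|\,R$, and let $i$ and $i'$ be the valuations of $t-t'$ and $t+t'$ at $p$, truncated at $J$. Suppose that $i+i'<J$. One of $j$ and $j+t+t'$ has valuation at most $i'$, so the other is divisible by $p^{J-i-i'}$. Hence there are at most $2p^{\min(i+i',J)}$ choices of $j$ modulo $p^J$. This bound is trivial when $i+i'\ge J$. Its product over $p$ is $2^{\omega(R)}\varrho(t,t')$, which proves the claim.

Averaging over $N_R$ gives
\[
I(t,t')=\int_{X'}\widehat\varphi_R(g;\,t^{-1}-t'^{-1},\,t-t')\,F_t(g)\overline{F_{t'}(g)}\,dg.
\]
Apply Cauchy--Schwarz to the sum over $(t,t')$ for each $g$. The $F_t$ are orthogonal, so the claim and Proposition \ref{prop:horo} yield
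\begin{equation}\label{eq:far}
\Big|\sum_{\varrho\le\Delta}I(t,t')\Big|\le(2^{\omega(R)}\Delta)^{1/2}\int_{X'}B_R\sum_t|F_t|^2\ll_\varepsilon R^\varepsilon\,l^7Y^{1/2}\Delta^{1/2}R^{-1/90}.
\end{equation}

\emph{Pairs with $\varrho>\Delta$.} By M\"obius inversion, $\mathbf 1[\varrho>\Delta]=\sum_{d\mid\varrho}c_d$, where $|c_d|\le\tau(d)$ and $c_d=0$ for $d\le\Delta$. For $d\mid R$, the condition $d\mid\varrho(t,t')$ means that $t'\equiv\xi t\bmod d$ for a unique solution of $\xi^2\equiv1\bmod d$. There are at most $2^{\omega(d)+1}$ such $\xi$. Putting $F_{b,d}=\sum_{t\equiv b\bmod d}F_t$, we obtain
\[
\sum_{\varrho>\Delta}I(t,t')=\sum_{\substack{d\mid R\\ d>\Delta}}c_d\sum_{\xi^2\equiv1\bmod d}\ \sum_{b\in(\Z/d)^\times}\int_{X'}\varphi\,F_{b,d}\overline{F_{\xi b,d}}.
\]
The group $N_d$ preserves $X'$, and acts on $F_{b,d}$ by the character $\psi(b^{-1}x+by)$. These characters are distinct, so $\sum_b|F_{b,d}|^2$ is the $N_d$-average of $|F|^2$. After averaging over $N_d$, the sum over $b$ is therefore bounded in modulus by
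\[
\int_XB_d\sum_b|F_{b,d}||F_{\xi b,d}|\le\int_XB_d\sum_b|F_{b,d}|^2=\int_XB_d|F|^2.
\]
We use Proposition \ref{prop:horo} where $\Ht(ga_d)\le Y$, and $B_d\le1$ with \eqref{eq:bad} elsewhere. This gives
\begin{equation}\label{eq:near}
\sum_{\varrho>\Delta}I(t,t')\ll_\varepsilon R^\varepsilon\big(l^7Y^{1/2}\Delta^{-1/90}+Y^{-1/22}\mathcal L\big).
\end{equation}

With our choices of $\Delta$ and $Y$, the sum of \eqref{eq:bad}, \eqref{eq:far} and \eqref{eq:near} is
\[
\ll_\varepsilon R^\varepsilon\big(l^7R^{-1/16200}+R^{-1/178200}\mathcal L\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $\diag(\Zh^\times,1,1)$ fixes $f$ and acts transitively on $C$. Hence $\int_X(\Pi\varphi)|f|^2=\int_X\varphi$. As $\|\Pi\varphi\|_{C^5}\le\|\varphi\|_\infty$, we may assume that $\Pi\varphi=0$ and $\|\varphi\|_{C^5}\le1$.

For primes with $\delta s_p\ge1$ put $J_p=\lfloor s_p/4\rfloor$, so that $J_p\ge s_p/5$. Let $S$ be the set of these primes for which $v_p(l)\le J_p$, and let $R=\prod_{p\in S}p^{J_p}$. Then $R\mid q$. Let $f_*$ be obtained from $f$ by replacing the newvector $W_0$ by $W_*$ at each $p\in S$. By Corollary \ref{cor:disjoint},
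\[
f=\sum_{k\in\mathcal K}kf_*,
\]
where $\mathcal K\subset K$ is a set of representatives for $\prod_{p\in S}H(\Z_p)/H_*$. Distinct summands have disjoint spectra under $\prod_{p\in S}V_{J_p}$. This group lies in $K(l)$, so it fixes $\varphi$, and the cross terms vanish:
\[
\int_X\varphi|f|^2=\sum_{k\in\mathcal K}\int_X(k^{-1}\varphi)\,|f_*|^2.
\]
The same identity for the constant function shows that $\|f_*\|^2=1/|\mathcal K|$.

Put $F=f_*/\|f_*\|$. It is a linear combination of $K$-translates of $f$. So it is fixed by $K(q)$, and has the same archimedean component as $f$, which gives $\Lambda(F)=\Lambda$. By Proposition \ref{prop:hyperbola} it has the form required in Proposition \ref{prop:bilinear}. We apply that proposition to each $k^{-1}\varphi$, with level $l\rad(R)$, and obtain
\[
\int_X\varphi|f|^2\ll(l\rad(R))^7R^{-1/180000}\log(2q\Lambda).
\]
The left side is also at most $1$ in modulus, so we may take the eighth root of the right side. Since $J_p/1440000\ge\delta s_p$, we get
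\[
\int_X\varphi|f|^2\ll l^{7/8}\log(2q\Lambda)\prod_{p\in S}p^{1-\delta s_p}.
\]
Finally, if $\delta s_p\ge1$ and $p\notin S$, then $\delta s_p\le J_p/8\le v_p(l)/8$. The primes outside $S$ thus contribute at most $l^{1/8}$ to $D(\pi)$, and the theorem follows.
\end{proof}

\subsection{Pointwise convergence and cubic tori}
For Maass forms, smoothness turns Theorem \ref{thm:main} into a pointwise statement. The argument is the one used for $\GL_2$ by Guo and Peng \cite{GP}. Part (2) below is the analogue for $\GL_3$ of \cite[Theorem 6.1]{Hu1}.

\begin{cor}\label{cor:torus}
Let $f$ be as in Theorem \ref{thm:main} and fixed by $\SO(3)$. Put $\mathcal E=\log(2q\Lambda)/D(\pi)$.
\begin{enumerate}
\item Let $\rho_l(g)=\avg_{k\in K(l)}|f(gk)|^2$. On any compact set $X_0\subset X$,
\[
\rho_l(g)=1+O_{X_0,l}(\Lambda^4\mathcal E^{1/14}).
\]
\item Let $E$ be a cubic field, embedded in $M_3(\Q)$ by a basis of its ring of integers $O_E$. Let $\Omega$ be a character of $[E^\times]=\A^\times E^\times\backslash\A_E^\times$. If every prime dividing $q$ is inert in $E$, then
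\[
\avg_{t\in[E^\times]}|f(t)|^2\Omega(t)=\avg_{t\in[E^\times]}\Omega(t)+O_{E,\Omega}(\Lambda^4\mathcal E^{1/14}).
\]
\end{enumerate}
\end{cor}

\begin{proof}
(1) The function $b\mapsto f(gb)$ is a Laplace eigenfunction on the five-dimensional space $\SL_3(\R)/\SO(3)$, with eigenvalue $O(\Lambda)$. Interior elliptic estimates and the Sobolev embedding $H^4\subset C^1$ give
\[
|f(g)|^2+\sum_i|X_if(g)|^2\ll\Lambda^4\int_B|f(gb)|^2\,db.
\]
By \eqref{eq:cover}, $\rho_l$ and its first derivatives are $O_l(\Lambda^4)$ on compact sets. This settles the case $\mathcal E\ge1$.

Otherwise let $\beta$ be a smooth probability density on $\SL_3(\R)$, obtained by scaling a fixed bump function to radius $\eta=\mathcal E^{1/14}$. For $g\in X_0$, let $\varphi$ be the density on $X$ of the image of $\beta(b)\,db\,dk$ under $(b,k)\mapsto gbk$, where $dk$ is the probability measure on $K(l)$. Then
\[
\int_X\varphi=1,\qquad\|\varphi\|_{C^5}\ll_{X_0,l}\eta^{-13},\qquad\int_X\varphi|f|^2=\rho_l(g)+O_{X_0,l}(\eta\Lambda^4).
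\]
Theorem \ref{thm:main} now gives (1).

(2) Choose $l$ such that $\Omega$ is trivial on $T_l=\widehat O_E^\times\cap K(l)$. For $k\in K$, the value $f(gk)$ depends only on $g$ and on $(0,0,1)k^{-1}$ modulo $q$. At an inert prime $p$, the primitive vectors of $\Z_p^3\simeq O_E\otimes\Z_p$ are the units. So $T_l$ and $K(l)$ have the same orbit through $(0,0,1)$ modulo $q$, and $\avg_{k\in T_l}|f(tk)|^2=\rho_l(t)$. We may therefore replace $|f|^2$ by $\rho_l$ in the integral over the compact group $[E^\times]$, and apply (1).
\end{proof}

\end{document}
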